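\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\let\ve=\varepsilon
\let\vp=\varphi
\let\ol=\overline
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Multilinear forms and moments of critical degree]{Multilinear forms with twisted $L$-functions\\ and moments of critical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving over the Cauchy--Schwarz bound for multilinear forms over $d$-tuples of Dirichlet characters, $d\ge2$, in which one factor is a central value of a twisted $L$-function and the other factors are arbitrary. As an application, we evaluate with a power saving moments of total degree $4d$ in such families. This is the critical degree, which for $d=1$ is that of the fourth moment of Dirichlet $L$-functions. The results hold at the central point, for a single arbitrary modulus $q$, and without the Ramanujan--Petersson conjecture. The main new input is that an automorphic function, sampled on a Hecke orbit, is Gowers uniform of every order on the multiplicative group modulo $q$.
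\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multilinear forms with twisted $L$-functions}
In the family of characters to one modulus $q$, central moments of degree four occupy a special place. The conductor is the fourth power of the size of the family, and orthogonality bounds the error term by a quantity as large as the main term. Young \cite{You} gained a power over this bound for the fourth moment of Dirichlet $L$-functions. The same was achieved for the second moment of twisted modular $L$-functions by Blomer and Mili\'cevi\'c \cite{BM} for factorable $q$, in \cite{BFKMM,KMS} for prime $q$, and by Mili\'cevi\'c, Qin and Wu \cite{MQW} and Pascadi \cite{Pas} for general $q$. Blomer and Pascadi \cite{BP} have since improved the exponent.

Fouvry, Kowalski and Michel \cite{FKM} placed such problems in the wider setting of \emph{toroidal families}. Let $G=(\Z/q\Z)^\times$. For $\bm\chi=(\chi_1,\dots,\chi_d)\in\widehat G^d$ and $v=(e_1,\dots,e_d)\in\Z^d$, put $\bm\chi^v=\chi_1^{e_1}\cdots\chi_d^{e_d}$. One then averages over $\bm\chi$ a product of $L$-values twisted by various monomials $\bm\chi^v$. The family has about $q^d$ members, so the critical degree is $4d$. For $d=1$, degrees two and three are studied in \cite{FKM,FKMS}. For larger $d$, the work closest to ours is that of Bettin \cite{Bet} and Nordentoft \cite{Nor} on characters whose product is trivial. There the degree is at most $2d+2$, which is less than $4d$ when $d\ge2$.

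In this paper we reach degree $4d$ in every dimension $d\ge2$. We call $v_1,\dots,v_{2d}\in\Z^d$ \emph{non-degenerate} if
\begin{equation}\label{nd}
\text{for $0<j<d$, each $j$-dimensional subspace of $\Q^d$ contains at most $2j-1$ of the $v_i$.}
\end{equation}
In other words, no smaller family is already critical. Examples are any $2d$ vectors in general position, the positive roots of type $B_2$ or $A_3$, and the eight vertices of $\{1\}\times\{0,1\}^3$. For functions $K_i:\widehat G\to\C$, we consider
\[
\Lambda(K_1,\dots,K_{2d})=\frac1{\vp(q)^d}\sum_{\bm\chi\in\widehat G^d}\prod_{i=1}^{2d}K_i(\bm\chi^{v_i}),
\qquad \|K\|^2=\frac1{\vp(q)}\sum_{\chi\in\widehat G}|K(\chi)|^2 .
\]
The Cauchy--Schwarz bound for this form is $q^\ve\prod_i\|K_i\|$. Our first theorem improves on it as soon as a single factor is a suitably normalized central value.

For a fraction $r=\pm m/n$ in lowest terms, let $H(r)=mn$. We put $c_q(r)=0$ if $(mn,q)>1$, and otherwise
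\begin{equation}\label{cq}
c_q\Big(\frac mn\Big)=\frac{\vp(q)}q\,\frac{\mathcal L_q-\log mn}{\sqrt{mn}},\qquad
c_q\Big(-\frac mn\Big)=-\frac{\vp(q)}q\,\frac{\pi}{2\sqrt{mn}}.
\end{equation}
Here $\mathcal L_q=\log\frac q{8\pi}+\gamma_0+2\sum_{p\mid q}\frac{\log p}{p-1}$, and $\gamma_0$ is Euler's constant.

\begin{theorem}\label{thmmain}
Let $d\ge2$, and let $v_1,\dots,v_{2d}\in\Z^d$ be non-degenerate. There is $\delta>0$ such that the following hold for every integer $q\ge3$ and all functions $K_2,\dots,K_{2d}$ on $\widehat G$. In both cases $K_1$ is zero on imprimitive characters.
\begin{enumerate}
\item[(i)] Let $f$ be a holomorphic or Maa\ss{} Hecke cusp form of level $1$, and for primitive $\chi$ let $K_1(\chi)=q^{-1/2}\tau(\ol\chi)L(1/2,f\otimes\chi)$, where $\tau$ is the Gauss sum. Then
\[
\Lambda(K_1,\dots,K_{2d})\ll q^{-\delta}\prod_{i\ge2}\|K_i\|.
\]
\item[(ii)] Let $1\le Q\le q^\delta$, and for primitive $\chi$ let $K_1(\chi)=|L(1/2,\chi)|^2-\sum_{H(r)\le Q}c_q(r)\chi(r)$. Then
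\[
\Lambda(K_1,\dots,K_{2d})\ll q^{\ve}Q^{-\delta}\prod_{i\ge2}\|K_i\|.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{remquad}
Such a saving cannot be deduced from bounds for $K_1$ and its Fourier transform, not even from the Lindel\"of hypothesis. Let $q$ be an odd prime, identify $\widehat G$ with $\Z/(q-1)\Z$, and put $K(j)=e(j^2/(2q-2))$. Then $K$ and $K^{-2}$ have modulus one and Fourier coefficients $O(q^{-1/2})$. Nevertheless $K(\chi)^{-2}K(\psi)^{-2}K(\chi\psi)K(\chi\ol\psi)=1$ identically. We must therefore show that central values do not imitate polynomial phases on $\widehat G$.
\end{remark}

\subsection{Moments of critical degree}
Let $\mathcal X(q)$ be the set of $\bm\chi\in\widehat G^d$ for which every $\bm\chi^{v_i}$ is primitive. It is either empty or of size $q^{d+o(1)}$; see Lemma~\ref{lemorth}.

\begin{theorem}\label{thmL}
Let $d\ge2$, let $v_1,\dots,v_{2d}\in\Z^d$ be non-degenerate, and let $1\le s\le 2d$. For $s<i\le2d$, let $f_i$ be a holomorphic or Maa\ss{} Hecke cusp form of level $1$, with Hecke eigenvalues $\lambda_i(n)$. There is $\delta>0$ such that, for every integer $q\ge3$,
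\[
\sum_{\bm\chi\in\mathcal X(q)}\ \prod_{i\le s}\big|L(1/2,\bm\chi^{v_i})\big|^2\prod_{i>s}L(1/2,f_i\otimes\bm\chi^{v_i})
=|\mathcal X(q)|\,\mathfrak M(q)+O(q^{d-\delta}).
\]
The main term is the absolutely convergent series
\begin{equation}\label{main}
\mathfrak M(q)=\sum_{\substack{r_1,\dots,r_{2d}\in\Q^\times\\ \prod_i r_i^{v_{ij}}=1\ (1\le j\le d)}}\ \prod_{i=1}^{2d}b_i(r_i).
\end{equation}
Here $b_i=c_q$ for $i\le s$. For $i>s$, we have $b_i(n)=\lambda_i(n)n^{-1/2}$ on positive integers coprime to $q$, and $b_i=0$ elsewhere.
\end{theorem}

We record two cases with $d=2$, writing $\sum^*$ for a sum over $\mathcal X(q)$. For prime $q$, the analogue in degree eight of Young's theorem is
\[
\sideset{}{^*}\sum_{\chi,\psi\bmod q}\big|L(\tfrac12,\chi)L(\tfrac12,\psi)L(\tfrac12,\chi\psi)L(\tfrac12,\chi\ol\psi)\big|^2=q^2P(\log q)+O(q^{2-\delta}).
\]
The polynomial $P$ is quartic, with leading coefficient $\sum_{r,t\in\Q_{>0}}(H(r)H(t)H(rt)H(r/t))^{-1/2}$. For $(q,6)=1$ and any three Hecke cusp forms $f,g,h$ of level $1$, we have
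\[
\frac1{|\mathcal X(q)|}\sideset{}{^*}\sum_{\chi,\psi\bmod q}|L(\tfrac12,\chi)|^2L(\tfrac12,f\otimes\psi)L(\tfrac12,g\otimes\chi\psi)L(\tfrac12,h\otimes\ol\chi\psi)=\frac{\vp(q)}q\mathcal L_q+O(q^{-\delta}).
\]
In contrast with \cite{BM,MQW}, no relation between the root numbers is required.

\begin{remark}
These results have definite limits. The exponents $\delta$ are effective but very small. At least one factor has to be $|L|^2$, so products of $2d$ cuspidal values are not covered by Theorem~\ref{thmL}. Theorem~\ref{thmmain} has no analogue for $d=1$, where one could take $K_2=\ol{K_1}$. In particular, we do not improve the exponents in \cite{MQW,BP}, and we do not evaluate the mean of $L(1/2,f\otimes\chi)L(1/2,g\otimes\chi)$ over a single character.
\end{remark}

\subsection{Notation}
We write $e(z)=e^{2\pi iz}$, and $\E$ for an average over a finite set. The letter $\ve$ stands for any small positive number, not always the same one. Implied constants may depend on $\ve$, the $v_i$, the cusp forms, and the order of a Gowers norm. We may and do assume that $q$ is large. For a fixed integer $D\ne0$, the equation $x^D=1$ has $O(q^\ve)$ solutions in $G$, and we use this without comment.

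Every function on $\widehat G$ has the form $K(\chi)=\sum_{x\in G}\kappa(x)\chi(x)$, and we call $\kappa$ its \emph{kernel}. The norms $\|\kappa\|_p$ refer to counting measure, so that $\|K\|=\|\kappa\|_2$.

\section{Outline of the treatment of multilinear forms}

We deduce Theorem~\ref{thmmain} from a combinatorial estimate and an automorphic one. They are stated in \S\ref{secstate}, combined in \S\ref{secproof}, and proved in Sections~\ref{seccomb} and~\ref{secgow}.

\subsection{Estimates in the sparse and dense regimes}\label{secstate}
By orthogonality, $\Lambda(K_1,\dots,K_{2d})$ equals
\[
\Lambda(\kappa_1,\dots,\kappa_{2d}):=\sum_{x\in V}\prod_{i=1}^{2d}\kappa_i(x_i),\qquad
V=\Big\{x\in G^{2d}:\prod_ix_i^{v_{ij}}=1\ \ (1\le j\le d)\Big\}.
\]
For $A\subset G$, let $E(A)$ be the number of solutions of $x_1x_2=x_3x_4$ in $A$. For $F:G\to\C$ and $k\ge2$, the Gowers norm \cite{Gow} is defined by
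\begin{equation}\label{gowers}
\|F\|_{U^k}^{2^k}=\E_{x\in G}\ \E_{h^{(0)},h^{(1)}\in G^k}\ \prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}F\big(xh_1^{(\omega_1)}\cdots h_k^{(\omega_k)}\big),
\end{equation}
where $\mathcal C$ is complex conjugation. It is unchanged by translations in $G$, by $x\mapsto\ol x$, and by multiplying $F$ by a character. For $Z\ge1$, we call $\kappa$ \emph{flat of size $Z$} if $|\kappa|\le Z^{-1/2}$ and $\kappa$ is supported on at most $Z$ points.

\begin{theorem}\label{thmcomb}
Assume \eqref{nd}, and let $c=1/(8d+4)$ and $\gamma\ge1/q$. Write $\Lambda=\Lambda(\kappa_1,\dots,\kappa_{2d})$ and $\Pi=\prod_{i\ge2}\|\kappa_i\|_2$.
\begin{enumerate}
\item[(a)] We have $\Lambda\ll q^\ve\|\kappa_1\|_2\,\Pi$.
\item[(b)] For each $j\ne1$, we have $\Lambda\ll q^\ve\|\kappa_1\|_1\|\kappa_j\|_\infty\prod_{i\ne1,j}\|\kappa_i\|_2$.
\item[(c)] If $\kappa_1$ is flat of size $Z$ and its support $A$ has $E(A)\le\gamma Z^3$, then $\Lambda\ll q^\ve\gamma^c\,\Pi$.
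\item[(d)] If $\kappa_1=q^{-1/2}F$ with $|F|\le1$ and $\|F\|_{U^{2d-1}}\le\gamma$, then $\Lambda\ll q^\ve\gamma^c\,\Pi$.
\end{enumerate}
\end{theorem}

Let $X_N=\Gamma_0(N)\backslash\SL_2(\R)$, with its invariant probability measure, and put
\[
u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
For $\Phi\in C^1(X_N)$, let $\|\Phi\|_*$ be the sum of the sup norms of $\Phi$ and of its right derivatives along a fixed basis of the Lie algebra. Multiplying out shows that, for $x\in G$,
\begin{equation}\label{flip}
\begin{pmatrix}-\ol x&(x\ol x-1)/q\\ q&-x\end{pmatrix}u\Big(\frac xq\Big)a(y)=u\Big(-\frac{\ol x}q\Big)a\Big(\frac1{q^2y}\Big)w.
\end{equation}

\begin{theorem}\label{thmgow}
For every $k\ge2$ there is $\delta_k\in(0,1)$ with the following property. Let $\Phi\in C^1(X_1)$ with $\|\Phi\|_*<\infty$, and for $y>0$ define $F_y(x)=\Phi(u(x/q)a(y))$ on $G$. Then
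\[
\|F_y-m(y)\|_{U^k}\ll q^{-\delta_k}\|\Phi\|_*
\]
uniformly in $y$, where $m(y)$ is a constant, piecewise continuous in $y$, with $|m(y)|\le\|\Phi\|_*$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thmmain}}\label{secproof}
The indicator function of the primitive characters has kernel $\nu=\sum_{e\mid q}\mu(e)\nu_e$, where $\nu_e$ is the uniform probability measure on $\{x\in G:x\equiv1\bmod q/e\}$. Hence
\begin{equation}\label{nu}
\|\nu\|_1\ll q^\ve.
\end{equation}
Suppose that $K_1(\chi)=\sum_x\kappa(x)\chi(x)$ for primitive $\chi$ only. Then the kernel of $K_1$ is $\kappa*\nu$, a combination of translates of $\kappa$. The hypotheses of Theorem~\ref{thmcomb} are invariant under translation, so it suffices to verify them for $\kappa$. In particular, we may subtract a constant from $\kappa$. We normalize $\|K_i\|=1$ for $i\ge2$, and put $k=2d-1$.

\begin{proof}[Proof of (i)]
Fix $W\in C_c^\infty(0,\infty)$ with $\int W(y)\dd y/y=1$. The Kirillov model of the representation of $\mathrm{PGL}_2(\R)$ attached to $f$ contains $C_c^\infty(\R^\times)$. So there is a smooth cuspidal function $\Phi$ on $X_1$ with
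\[
\Phi(u(t)a(y))=\sum_{n\ge1}\frac{\lambda_f(n)}{\sqrt n}W(ny)e(nt).
\]
This function and its derivatives decay rapidly in the cusp. Thus $\|\Phi\|_*\ll1$, and by \eqref{flip} we have $F_y\ll\max(y,1/(q^2y))^{-10}$. For primitive $\chi$, analytic continuation from large $\Re z$ gives
\[
\sum_{x\in G}\chi(x)\int_0^\infty F_y(\ol x)y^{z}\frac{\dd y}y=\tau(\ol\chi)L(\tfrac12+z,f\otimes\chi)\int_0^\infty W(y)y^z\frac{\dd y}y .
\]
Setting $z=0$, we may take
\[
\kappa(x)=q^{-1/2}\int_{q^{-3}}^{q}\big(F_y(\ol x)-m(y)\big)\frac{\dd y}y+O(q^{-10}).
\]
The integral is $O(\log q)$, and its $U^k$ norm is $O(q^{-\delta_k}\log q)$ by Theorem~\ref{thmgow}. Parts (d) and (a) of Theorem~\ref{thmcomb} now give $\Lambda\ll q^{-c\delta_k+\ve}$.
\end{proof}

\begin{proof}[Proof of (ii)]
Put $\eta=c\delta_k/3$, and let $Q\le q^\eta$. For primitive $\chi$ with $\chi(-1)=(-1)^{\mathfrak a}$, $\mathfrak a\in\{0,1\}$, the functional equation gives
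\[
|L(\tfrac12,\chi)|^2=2\sum_{m,n\ge1}\frac{\chi(m)\ol\chi(n)}{\sqrt{mn}}W_{\mathfrak a}\Big(\frac{mn}q\Big),\qquad
W_{\mathfrak a}(y)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac14+\frac{\mathfrak a+z}2)^2}{\Gamma(\frac14+\frac{\mathfrak a}2)^2}(\pi y)^{-z}\frac{\dd z}z.
\]
Extracting the common factor of $m$ and $n$, we obtain
\begin{equation}\label{afe}
|L(\tfrac12,\chi)|^2=\sum_\pm\sum_{(m,n)=1}\frac{\chi(\pm m)\ol\chi(n)}{\sqrt{mn}}U_\pm\Big(\frac{mn}q\Big),\qquad
U_\pm(y)=\sum_{(g,q)=1}\frac{(W_0\pm W_1)(g^2y)}g .
\end{equation}
Both $U_\pm(y)$ and $yU_\pm'(y)$ are $\ll_A(1+y)^{-A}\log(2+1/y)$. We move the contour to $\Re z=-1/4$, crossing a double pole at $z=0$. Since $\frac{\Gamma'}\Gamma(\frac14+\frac{\mathfrak a}2)=-\gamma_0-\log8-(-1)^{\mathfrak a}\frac\pi2$, we find for $(mn,q)=1$ that
\[
(mn)^{-1/2}U_\pm(mn/q)=c_q(\pm m/n)+O\big(q^{\ve}(mnq)^{-1/4}\big).
\]
The terms with $mn\le Q$ therefore cancel the polynomial subtracted in $K_1$, up to a kernel whose $\ell^1$ norm is
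\begin{equation}\label{short}
\ll q^{-1/4+\ve}Q^{3/4}\ll Q^{-1}.
\end{equation}
This is acceptable by Theorem~\ref{thmcomb}(a). To the terms with $mn>Q$ we apply smooth dyadic partitions of unity, so that $m\in[M/2,2M]$ and $n\in[N/2,2N]$ with $M,N\ge1$. The boxes with $MN>q^{1+\eta}$ are negligible. The sign $\pm$ merely translates a kernel, and we ignore it.

\emph{Case I: $Q/4<MN\le q^{1-\eta}$.} Put $Z=4MN$, so that $Z<q$. Distinct reduced fractions $m/n$ in the box are then distinct modulo $q$. Thus the kernel is $O(\log q)$ times a flat function of size $Z$. The energy of its support is at most the number of solutions of
\[
m_1m_2n_3n_4\equiv m_3m_4n_1n_2\pmod q,
\]
which is $\ll q^\ve Z^2(1+Z^2/q)$ by the divisor bound. By Theorem~\ref{thmcomb}(c), the box contributes $\ll q^\ve(Z^{-1}+Z/q)^c\ll q^\ve Q^{-c}$.

\emph{Case II: $q^{1-\eta}<MN\le q^{1+\eta}$.} The condition $mn>Q$ is now automatic. The box equals
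\[
(MN)^{-1/2}\sum_{(m,n)=1}\chi(m)\ol\chi(n)\,\Omega\Big(\frac nN,\frac mM\Big),
\]
where $\Omega$ is supported in $[1/2,2]^2$ and has $C^1$ norm $O(\log q)$. For $e\mid q$ and $x\in G$, let $B_e(x)$ be the sum of $\Omega(n/N,m/M)$ over the pairs with
\[
m\equiv xn\pmod q,\qquad e\mid n,\qquad (m,n)\mid q^\infty .
\]
By M\"obius inversion, the sum over $(m,n)=1$ is $\sum_{x\in G}\chi(x)\sum_{e\mid q}\mu(e)B_e(x)$. The conditions force $e\mid m$, so $B_e(x)$ depends only on $x\bmod q/e$. As $\chi$ is primitive, only $e=1$ survives.

Write $m=xn+lq$. Then $(m,n)\mid q^\infty$ if and only if $(n,l)\mid q^\infty$. With $y=M/(qN)$ and $\rho=(MN/q)^{1/2}$, the row vector $(n,l)\,u(x/q)a(y)$ equals $\rho\cdot(n/N,m/M)$. Hence $B_1(x)=\Phi(u(x/q)a(y))$, where
\[
\Phi(g)=\sum_{\substack{h\mid q^\infty\\h\le q^2}}\ \sum_{\substack{\xi\in\Z^2\\ \text{primitive}}}\Omega\Big(\frac h\rho\,\xi g\Big).
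\]
There are $O(q^\ve)$ values of $h$, and a unimodular lattice has $O(1+R^2)$ primitive vectors of length at most $R$. It follows that $\|\Phi\|_*\ll q^{\eta+\ve}$. By Theorem~\ref{thmgow}, after subtracting a constant, the kernel $(MN)^{-1/2}B_1$ is $O(q^{2\eta})$ times a function as in Theorem~\ref{thmcomb}(d) with $\gamma=q^{-\delta_k}$. So the box contributes $\ll q^{2\eta-c\delta_k+\ve}=q^{-\eta+\ve}$.

Summing over the $O(\log^2q)$ boxes proves (ii) with $\delta=\eta$.
\end{proof}

\subsection{Ideas behind Theorems~\ref{thmcomb} and~\ref{thmgow}}
Condition \eqref{nd} implies that the bound (a) can be nearly attained only by kernels whose supports have comparable sizes. If these supports are sparse, they must look like subgroups, and a set of fractions of bounded height does not. If they are dense, the form is governed by a Gowers norm, by the Cauchy--Schwarz argument of Gowers \cite{Gow} and Green--Tao \cite{GT}.

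The Gowers norm of $F_y$ is an average of correlations of its dilates $F_y(hx)$, with $h$ as large as $q$. Such correlations are the subject of the unipotent mixing conjecture of Blomer and Michel \cite{BMi}, and we do not estimate them individually. Instead, positivity lets us replace the dilations by products of small primes. The correlation is then the average of one automorphic function of small level. Dilation by small primes is used in a related way in \cite{ELS}.

\section{Multilinear forms with arbitrary kernels}\label{seccomb}

\subsection{Counting points of $V$ in a product set}
Condition \eqref{nd} shows that the $v_i$ are nonzero, pairwise non-proportional, and span $\Q^d$. It also shows that every hyperplane misses at least three of them. If $\mathrm{rk}\,S$ denotes the rank of $(v_i)_{i\in S}$, then
\begin{equation}\label{rank}
|S|\le2\,\mathrm{rk}\,S-1\qquad\text{for }\emptyset\ne S\subsetneq\{1,\dots,2d\}.
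\end{equation}
We call $B\subset\{1,\dots,2d\}$ a basis if $(v_i)_{i\in B}$ is a basis of $\Q^d$. By a theorem of Edmonds \cite{Edm}, the convex hull of the indicator vectors of the bases is the set of $t\in\R_{\ge0}^{2d}$ such that $\sum_it_i=d$ and $\sum_{i\in S}t_i\le\mathrm{rk}\,S$ for all $S$.

\begin{lemma}\label{lemcount}
Let $A_i\subset G$ and $Z_i\ge\max(1,|A_i|)$, and put $Y=\max_iZ_i$. The number $\mathcal N$ of points of $V$ in $A_1\times\dots\times A_{2d}$ satisfies
\begin{align}
\mathcal N&\ll q^\ve Z_i\prod_{l\ne i,j}Z_l^{1/2}\qquad\text{for all }i\ne j,\label{N1}\\
\mathcal N&\ll q^\ve Y^d\big(E(A_1)/Y^3\big)^{1/4}.\label{N2}
\end{align}
\end{lemma}

\begin{proof}
If $B$ is a basis, then the coordinates outside $B$ determine $x\in V$ up to $O(q^\ve)$ choices. Hence $\mathcal N\ll q^\ve\prod_{l\notin B}Z_l$. Let $t_i=0$, $t_j=1$, and $t_l=1/2$ for all other $l$. By \eqref{rank}, the vector $t$ is a convex combination of indicator vectors of bases. The corresponding geometric mean of our bounds is \eqref{N1}.

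For \eqref{N2}, take a basis $B\ni1$. The hyperplane spanned by the vectors indexed by $B\setminus\{1\}$ misses $v_1$ and two further vectors $v_j,v_l$, with $j,l\notin B$. Fix the other $d-2$ coordinates outside $B$, in at most $Y^{d-2}$ ways. An integral linear form defining the hyperplane yields an equation
\[
x_1^{D}x_j^{D'}x_l^{D''}=\xi,
\]
with fixed nonzero exponents and fixed $\xi\in G$. Let $T$ be the number of its solutions in $A_1\times A_j\times A_l$. Each solution gives $O(q^\ve)$ points of $V$. Two applications of the Cauchy--Schwarz inequality give
\[
T^2\ll q^\ve Y\,\#\big\{(x_1/x_1')^D=(x_j'/x_j)^{D'}\big\}\ll q^\ve Y\,E(A_1)^{1/2}E(A_j)^{1/2}.
\]
Since $E(A_j)\le Y^3$, we obtain \eqref{N2}.
\end{proof}

\subsection{Control by a Gowers norm}
\begin{lemma}\label{lemvN}
If $F_1,\dots,F_{2d}:G\to\C$ are bounded by $1$, then
\[
\sum_{x\in V}\prod_iF_i(x_i)\ll q^{d+\ve}\|F_1\|_{U^{2d-1}}.
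\]
\end{lemma}

\begin{proof}
Let $k=2d-1$. For each $j\ge2$, the vectors other than $v_1$ and $v_j$ span $\Q^d$. So there is an integral relation $\sum_ie_{ji}v_i=0$ with $e_{jj}=0$ and $e_{j1}=D$, and we may take the same $D\ne0$ for all $j$. Since $(t^{e_{ji}})_i\in V$ for every $t\in G$, the sum equals
\[
\sum_{x\in V}\ \E_{t_2,\dots,t_{2d}\in G}\ \prod_iF_i\Big(x_i\prod_jt_j^{e_{ji}}\Big).
\]
For $i\ge2$, the $i$-th factor does not depend on $t_i$. Applying the Cauchy--Schwarz inequality once for each $t_i$, we bound the inner average by the $U^k$ norm of $h\mapsto F_1(x_1h)$ on the subgroup $G^D$ of $D$-th powers. This norm equals
\[
[G:G^D]^{(k+1)/2^k}\,\|F_1\mathbf 1_{x_1G^D}\|_{U^k}.
\]
The index is $O(q^\ve)$. The indicator function of a coset is an average of characters multiplied by constants of modulus one, so the last norm is at most $\|F_1\|_{U^k}$. Finally, $|V|\ll q^{d+\ve}$.
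\end{proof}

\subsection{Proof of Theorem~\ref{thmcomb}}
Suppose that $\|\kappa\|_2\le1$. The restriction of $\kappa$ to the set where $2^{-h}<|\kappa|\le2^{1-h}$ is twice a flat function of size $4^h$. So $\kappa$ is a sum of $O(\log q)$ such pieces and of a remainder bounded by $q^{-4d}$. After normalizing the norms in the statement to be $1$, all kernels are bounded by $1$, and the remainders contribute $O(q^{-2d})$. Thus every kernel that enters through its $\ell^2$ norm may be assumed flat, of size $Z_i$ say.

For (b), it suffices to treat the indicator function $\kappa_1$ of a point. We then apply \eqref{N1} with $i=1$, $Z_1=1$ and $A_j=G$.

In the other parts all the kernels are flat, with $Z_1=q$ in (d). Let $R=\max_iZ_i/\min_iZ_i$. By \eqref{N1},
\begin{equation}\label{unbal}
\Lambda\ll q^\ve R^{-1/2},
\end{equation}
which proves (a). In case (c) we have $\prod_iZ_i^{1/2}\ge(Y/R)^d$, so \eqref{N2} gives $\Lambda\ll q^\ve R^d\gamma^{1/4}$. In case (d) we have $|\kappa_i|\le(R/q)^{1/2}$ for all $i$, so Lemma~\ref{lemvN} gives $\Lambda\ll q^\ve R^d\gamma$. We may assume that $\gamma\le1$. We use these last two bounds when $R\le\gamma^{-1/(4d+2)}$, and \eqref{unbal} otherwise. This proves (c) and (d). \qed

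\section{Gowers norms on Hecke orbits}\label{secgow}

\subsection{Spectral input}
We use two standard facts, both uniform in $N$. The first is that
\begin{equation}\label{mix}
\int_{X_N}\Phi(xg)\ol{\Psi(x)}\dd x=\int_{X_N}\Phi\int_{X_N}\ol\Psi+O\big(\|g\|^{-1/3}\|\Phi\|_*\|\Psi\|_*\big)
\end{equation}
for $g\in\SL_2(\R)$, where $\|g\|$ is the operator norm. This follows from Selberg's bound $\lambda_1\ge3/16$ and \cite{CHH}; see \cite[\S9.1]{Ven}. The second is that, for a prime $\ell\nmid N$, the Hecke operator
\[
T_\ell\Phi(g)=\E_{\sigma\in\Gamma_0(N\ell)\backslash\Gamma_0(N)}\Phi(a(\ell)\sigma g)
\]
has norm at most $2\ell^{-1/4}$ on the functions of mean zero in $L^2(X_N)$. This follows from the bounds in \cite{Kim}.

\subsection{Rational points on a closed horocycle}
The next lemma is of a known type, and its proof follows Venkatesh \cite[\S3]{Ven}. We include it because we need the dependence on $N$.

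\begin{lemma}\label{lemequi}
For $\Phi\in C^1(X_N)$ and $1/q\le y\le1$, we have
\[
\E_{x\in G}\Phi\big(u(x/q)a(y)\big)=\int_{X_N}\Phi+O\big(q^\ve Ny^{1/1104}\|\Phi\|_*\big).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{horo}
\int_0^1\Phi(u(t)a(y))\dd t=\int_{X_N}\Phi+O\big(N^2y^{1/24}\|\Phi\|_*\big).
\end{equation}
For both claims we may assume that $\|\Phi\|_*\le1$ and that $\Phi$ has mean zero. Let $\beta$ be a smooth probability density, for right Haar measure, on the lower triangular group. We take it supported within a small distance $\rho$ of the identity, with $C^1$ norm $O(\rho^{-3})$. Extend it by $\beta(u(t)b)=\beta(b)$, and put $\Theta(g)=\sum_{\sigma\in u(\Z)\backslash\Gamma_0(N)}\beta(\sigma g)$. A unimodular lattice has at most one primitive vector near $(0,1)$, so $\|\Theta\|_*\ll\rho^{-3}$.

Unfolding $\Theta$ and applying \eqref{mix}, we obtain
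\[
\int_0^1\!\!\int\Phi(u(t)\,b\,a(y))\beta(b)\dd b\dd t\ll[\SL_2(\Z):\Gamma_0(N)]\,\rho^{-3}y^{1/6}.
\]
Since $y\le1$, the matrix $a(y)^{-1}ba(y)$ lies within $O(\rho)$ of the identity. The left side is therefore the integral in \eqref{horo}, up to $O(\rho)$. Taking $\rho\asymp y^{1/24}$ proves \eqref{horo}.

Now let $P=y^{-1/552}$. For $e\mid q$, let $S_e$ be the average of $\Phi(u(ex/q)a(y))$ over all $x\bmod q/e$. The average in the lemma equals $\frac q{\vp(q)}\sum_{e\mid q}\frac{\mu(e)}eS_e$, and the terms with $e>P$ contribute $O(q^\ve/P)$.

For $e\le P$, the points in $S_e$ are $a(y)u(x\theta)$, where $\theta=e/(qy)\le P$. Choose an integer multiple $\theta'$ of $\theta$ in $[1,2P]$, put $J=\lceil P^9\rceil$, and let
\[
\Psi(g)=\E_{1\le j\le J}\Phi(gu(j\theta')).
\]
Replacing $\Phi$ by $\Psi$ does not change $S_e$. Hence $|S_e|^2$ is at most the average over $\theta\Z$ of the function $h(t)=|\Psi(a(y)u(t))|^2$. This function is nonnegative, has period $1/y$, and satisfies $h'\ll1$. We compare each $h(x\theta)$ with the mean of $h$ over the adjacent interval of length $\min(\theta,1/P)$. This gives
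\[
|S_e|^2\ll P^{-1}+P^2\int_0^1|\Psi(u(t)a(y))|^2\dd t.
\]
We have $\||\Psi|^2\|_*\ll(JP)^2$, and $\int|\Psi|^2\ll J^{-1/3}$ by \eqref{mix}. So \eqref{horo} yields
\[
|S_e|^2\ll P^{-1}+N^2P^{22}y^{1/24}\ll N^2P^{-1},
\]
and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thmgow}}
We normalize $\|\Phi\|_*\le1$. By \eqref{flip}, after replacing $\Phi$ by its right translate under $w$ and $x$ by $-\ol x$ if necessary, we may assume that $y\ge1/q$.

Let $L$ be a small fixed power of $q$, and let $\mathcal P$ be the set of primes in $[L,2L]$ that do not divide $q$. Then $|\mathcal P|\gg Lq^{-\ve}$. For any $F:G\to\C$, the Cauchy--Schwarz inequality gives
\[
\E_{x,h,h'\in G}F(xh)\ol{F(xh')}=\Big|\E_{x\in G}F(x)\Big|^2\le\E_{x\in G}\ \E_{\ell,\ell'\in\mathcal P}F(x\ell)\ol{F(x\ell')}.
\]
We apply this in \eqref{gowers} to each pair $h_j^{(0)},h_j^{(1)}$ in turn, holding the other pairs fixed. For $F\ll1$, it follows that
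\begin{equation}\label{local}
\|F\|_{U^k}^{2^k}\ll\frac{q^\ve}L+\max\Big|\E_{x\in G}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}F\big(x\ell_1^{(\omega_1)}\cdots\ell_k^{(\omega_k)}\big)\Big|,
\end{equation}
where the maximum is over $2k$ distinct primes $\ell_j^{(0)},\ell_j^{(1)}\in\mathcal P$. Put $\alpha=1/(2^{k+2}(2k+2))$.

\emph{Case I: $1/q\le y\le q^{-\alpha}$.} We take $m(y)=\int\Phi$ and $\Phi_0=\Phi-m(y)$. For a function $\Psi$ on $X_N$, let
\[
\Psi^{[\ell]}(g)=\Psi\big(a(\ell)\,g\,a(1/\ell)\big).
\]
This is a function on $X_{N\ell}$, with $\|\Psi^{[\ell]}\|_*\ll\ell\|\Psi\|_*$ and $\Psi^{[\ell]}(u(t)a(y))=\Psi(u(\ell t)a(y))$. For $1\le j\le k$, write $\ell=\ell_j^{(0)}$ and $\ell'=\ell_j^{(1)}$, and define
\[
\Phi_j=\Phi_{j-1}^{[\ell]}\,\ol{\Phi_{j-1}^{[\ell']}}.
\]
Then $\Phi_j\ll1$, the level of $\Phi_k$ is $O(L^{2k})$, and $\|\Phi_k\|_*\ll L^k$. For $F=F_y-m(y)$, the product in \eqref{local} is $\Phi_k(u(x/q)a(y))$.

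Let $N$ be the level of $\Phi_{j-1}$. The coset space $\Gamma_0(N\ell\ell')\backslash\Gamma_0(N)$ is the product of the coset spaces for $\ell$ and for $\ell'$. Hence
\[
\int\Phi_j=\int_{X_N}(T_\ell\Phi_{j-1})(ga(1/\ell))\,\ol{(T_{\ell'}\Phi_{j-1})(ga(1/\ell'))}\dd g=\Big|\int\Phi_{j-1}\Big|^2+O(L^{-1/2}).
\]
Since $\int\Phi_0=0$, induction gives $\int\Phi_k\ll L^{-1/2}$. By Lemma~\ref{lemequi} and \eqref{local},
\[
\|F_y-m(y)\|_{U^k}^{2^k}\ll q^\ve\big(L^{-1/2}+L^{3k}q^{-\alpha/1104}\big).
\]
This saves a power of $q$ when $L^{3k+1}=q^{\alpha/1104}$.

\emph{Case II: $y>q^{-\alpha}$.} The function $t\mapsto\Phi(u(t)a(y))$ on $\R/\Z$ has derivative $O(q^\alpha)$, and we let $m(y)$ be its mean. Its Fej\'er mean of order $q^{2\alpha}$ gives
\[
F_y(x)-m(y)=\sum_{0<|n|\le q^{2\alpha}}z_n\,e(nx/q)+O(q^{-\alpha+\ve}),\qquad|z_n|\le1.
\]
For $F(x)=e(nx/q)$, the average in \eqref{local} is $1/\vp(q)$ times a Ramanujan sum. Its argument is the nonzero integer $n\prod_j(\ell_j^{(0)}-\ell_j^{(1)})$, so the average is $O(q^{2\alpha-1+\ve}L^k)$. Taking $L=q^{1/(2k+2)}$, we obtain $\|F\|_{U^k}\ll q^{-4\alpha+\ve}$. The triangle inequality now gives $\|F_y-m(y)\|_{U^k}\ll q^{-\alpha+\ve}$. \qed

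\section{Evaluation of the moments}

\subsection{Preliminary steps}
Let $K_i(\chi)$ be $|L(1/2,\chi)|^2$ for $i\le s$, and $L(1/2,f_i\otimes\chi)$ for $i>s$. Let $S_{i,Q}(\chi)=\sum_{H(r)\le Q}b_i(r)\chi(r)$. We set all these functions equal to zero on imprimitive characters. The Kim--Sarnak bound \cite{Kim} gives $\lambda_i(n)\ll n^{1/8}$, so
\begin{equation}\label{bbound}
b_i(r)\ll H(r)^{-3/8}\log q .
\end{equation}

\begin{lemma}\label{lemfirst}
For $1\le Q\le q^{1/10}$, we have $\|K_i\|+\|S_{i,Q}\|\ll q^\ve$, and the kernel of $K_i-S_{i,Q}$ is $O(q^\ve Q^{-1/3})$ at every point.
\end{lemma}

\begin{proof}
The first claim is the usual consequence of the approximate functional equation, orthogonality, and the Rankin--Selberg bound. For the second, by \eqref{nu}, we may use any kernel that represents $K_i-S_{i,Q}$ on primitive characters.

Let $i\le s$. We use \eqref{afe}. The terms with $mn\le Q$ are covered by \eqref{short}, which holds for $Q\le q^{1/10}$. A dyadic box contains $O(1+MN/q)$ coprime pairs with $\pm m\equiv xn\bmod q$, since these are primitive vectors in a lattice of covolume $q$. So the terms with $mn>Q$ contribute $O(q^\ve Q^{-1/2})$ at each $x$.

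Let $i>s$. By \cite[Theorem 5.3, Proposition 5.4]{IK},
\[
L(\tfrac12,f_i\otimes\chi)=\sum_n\frac{\lambda_i(n)\chi(n)}{\sqrt n}W\Big(\frac n{q^{3/2}}\Big)\pm\frac{\tau(\chi)^2}q\sum_n\frac{\lambda_i(n)\ol\chi(n)}{\sqrt n}W\Big(\frac n{q^{1/2}}\Big),
\]
where $W$ decays rapidly and $W(y)=1+O(y^{1/8})$. The function $W$ and the sign depend on $\chi$ only through its parity, which we detect with $(1\pm\chi(-1))/2$. After subtracting $S_{i,Q}$, the terms of the first sum in any one residue class total
\[
\ll q^{-3/16}+Q^{-3/8}+q^{-1/16+\ve}.
\]
In the second sum we write $\tau(\chi)^2=\sum_{x\in G}S(x,1;q)\chi(x)$. By Weil's bound for the Kloosterman sum, its kernel is $\ll q^{-1/2+5/16+\ve}$. Both estimates are $O(q^\ve Q^{-1/3})$.
\end{proof}

\begin{lemma}\label{lemorth}
For $z=(z_1,\dots,z_d)\in G^d$, we have
\[
\frac1{\vp(q)^d}\sum_{\bm\chi\in\mathcal X(q)}\chi_1(z_1)\cdots\chi_d(z_d)\ll q^{-1+\ve}\,(z_1-1,\dots,z_d-1,q).
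\]
If $\mathcal X(q)$ is not empty, then $|\mathcal X(q)|\gg q^{d-\ve}$.
\end{lemma}

\begin{proof}
The left side is a product over the prime powers $p^e\,\|\,q$. Let $U$ be the kernel of $(\Z/p^e\Z)^\times\to(\Z/p^{e-1}\Z)^\times$, a cyclic group of order $p$ or $p-1$. The local condition is that no $\bm\chi^{v_i}$ is trivial on $U$. It depends only on the restriction of $\bm\chi$ to $U^d$, so the local factor vanishes unless $z\in U^d$.

The condition fails for a proportion $O(1/p)$ of all $\bm\chi$. Hence the local factor is $O(1/p)$ for $z\in U^d\setminus\{1\}$. For $z=1$ it is at most $1$, and it is either zero or at least $\max(p^{-d},1-O(1/p))$. Both claims follow on multiplying over $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmL}}
The moment equals $\vp(q)^d\Lambda(K_1,\dots,K_{2d})$. Let $\delta_*$ be the exponent in Theorem~\ref{thmmain}, and let $Q=q^\eta$ with $0<\eta\le\min(\delta_*,1/30)$.

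By Theorem~\ref{thmmain}(ii) and Lemma~\ref{lemfirst}, replacing $K_1$ by $S_{1,Q}$ changes $\Lambda$ by $O(q^\ve Q^{-\delta_*})$. The kernel of $S_{1,Q}$ has $\ell^1$ norm $O(q^\ve Q^{1/2})$. So, by Theorem~\ref{thmcomb}(b) and Lemma~\ref{lemfirst}, we may then replace $K_i$ by $S_{i,Q^3}$ for $i=2,\dots,2d$ in turn, each time with error $O(q^\ve Q^{1/2}Q^{-1})$.

We expand the short polynomials and sum over $\bm\chi\in\mathcal X(q)$. A tuple $(r_i)$ gives the character sum of Lemma~\ref{lemorth}, with $z_j=\prod_ir_i^{v_{ij}}$. These are rational numbers of height $Q^{O(1)}$. If one of them differs from $1$, then the greatest common divisor in that lemma is $O(Q^{O(1)})$. Thus, for some $C$ depending only on the $v_i$,
\[
\Lambda(K_1,\dots,K_{2d})=\frac{|\mathcal X(q)|}{\vp(q)^d}\,\mathfrak M'+O\Big(q^\ve\big(Q^{-\delta_*}+Q^{-1/2}+Q^Cq^{-1}\big)\Big),
\]
where $\mathfrak M'$ is the series \eqref{main} restricted to $H(r_1)\le Q$ and $H(r_i)\le Q^3$ for $i\ge2$.

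It remains to complete the series. For a tuple in \eqref{main} and a prime $p$, the valuations $e_i=\mathrm{ord}_p\,r_i$ satisfy $\sum_ie_iv_i=0$. No two of the $v_i$ are proportional, so either all $e_i$ vanish or $\sum_i|e_i|\ge3$. For $\sigma>1/3$, the sum of $\prod_iH(r_i)^{-\sigma}$ over these tuples is therefore at most
\[
2^{2d}\prod_p\big(1+O(p^{-3\sigma})\big)<\infty.
\]
We take $\sigma=3/8-1/25$. Together with \eqref{bbound}, this shows that \eqref{main} converges absolutely and that $\mathfrak M(q)-\mathfrak M'\ll q^\ve Q^{-1/25}$. Choosing $\eta<1/(2C)$ finishes the proof. \qed

\begin{thebibliography}{99}
\bibitem{Bet} S. Bettin, \emph{High moments of the Estermann function}, Algebra Number Theory 13 (2019).
\bibitem{BFKMM} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c, \emph{On moments of twisted $L$-functions}, Amer. J. Math. 139 (2017).
\bibitem{BMi} V. Blomer and Ph. Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. 151 (2023).
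\bibitem{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. 25 (2015).
\bibitem{BP} V. Blomer and A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{Edm} J. Edmonds, \emph{Submodular functions, matroids, and certain polyhedra}, in: Combinatorial Structures and their Applications, Gordon and Breach, 1970.
\bibitem{ELS} M. Einsiedler, M. Luethi and N. Shah, \emph{Primitive rational points on expanding horocycles in products of the torus with the modular surface}, Ergodic Theory Dynam. Systems 41 (2021).
\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Toroidal families and averages of $L$-functions, I}, Acta Arith. 214 (2024).
\bibitem{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel and W. Sawin, \emph{Toroidal families and averages of $L$-functions, II: cubic moments}, arXiv:2603.10746.
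\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).
\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Kim} H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with Appendix 2 by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).
\bibitem{KMS} E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. 186 (2017).
\bibitem{MQW} D. Mili\'cevi\'c, X. Qin and X. Wu, \emph{Bilinear forms with Kloosterman sums and moments of twisted $L$-functions}, arXiv preprint, November 2025.
\bibitem{Nor} A. C. Nordentoft, \emph{Wide moments of $L$-functions II: Dirichlet $L$-functions}, Q. J. Math. 74 (2023).
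\bibitem{Pas} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, arXiv preprint, 2025.
\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem{You} M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. 173 (2011).
\end{thebibliography}

\end{document}
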